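\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}

\begin{document}

\title[Free group algebras in skew fields of fractions]{Free group algebras in Hughes-free skew fields and in skew fields of fractions of noetherian domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find noncommutative free group algebras in the Malcev-Neumann skew field of fractions of every crossed product of a noncommutative ordered group. In characteristic zero, we find them in the Hughes-free skew field of fractions of the group algebra of every locally indicable group that is not locally abelian-by-finite, which is best possible. The methods also prove Makar-Limanov's conjecture, with free group algebras, for the skew field of fractions of every finitely generated noetherian domain over $\CC$.
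\end{abstract}

\maketitle

\section*{Introduction}

Let $D$ be a skew field that is infinite dimensional over its center $Z$ and finitely generated over $Z$ as a skew field. Consider the following two assertions.
\begin{enumerate}
\item[(A)] $D$ contains a noncommutative free $Z$-algebra.
\item[(GA)] $D$ contains the group $Z$-algebra of a noncyclic free group.
\end{enumerate}
The first was conjectured by Makar-Limanov \cite{MLconj}, and the second is the form studied by S\'anchez \cite{S1}. They are equivalent when $Z$ is uncountable \cite{GS}. Some restriction on $D$ is needed, since the recent preprint \cite{OAI} constructs a countable such $D$ that is algebraic over $Z$. We establish (GA) for two large classes.

\medskip

The first class comes from groups. S\'anchez \cite{S1} found free group algebras in the Malcev-Neumann skew field of fractions of the group ring $K[G]$, for $K$ a skew field and $G$ a noncommutative ordered group. His result for crossed products requires a further hypothesis, which excludes all nilpotent groups. Ferreira, Gon\c calves and S\'anchez \cite{FGS} treated Hughes-free skew fields of group algebras of poly-orderable groups, and of locally indicable groups having a free monoid or a suitable nilpotent section. Bell and Gon\c calves \cite{BG} treated skew fields with a solvable subgroup that is not locally abelian-by-finite, obtaining free group algebras when the center is uncountable.

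Our main result is Theorem~\ref{theo:main}. It extends the theorem of \cite{S1} to \emph{all crossed products}. For group rings of characteristic zero, it also extends that theorem to \emph{all locally indicable groups} that are not locally abelian-by-finite. The remaining groups give no free algebras over a commutative field. The center may be countable throughout.

\medskip

The second class is ring theoretic. Let $A$ be a finitely generated noetherian domain over $\CC$. Bell and Rogalski \cite{BR2} showed that its skew field of fractions either contains a free algebra or is left algebraic over every maximal subfield. They proved (A) in Gelfand-Kirillov dimension less than three, and left a Kurosh-type problem in general. We resolve this remaining case. Theorem~\ref{theo:uncountable} proves (GA) for every skew field of characteristic zero with uncountable center and a finitely generated maximal subfield. Hence (GA) holds for the skew field of fractions of every such $A$ (Corollary~\ref{coro:noetherian}).

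\medskip

Section~\ref{sec:prelim} collects the known results that we need. Section~\ref{sec:technical} contains two tools. The first is a criterion for two algebras of rational functions to generate their free product. It develops the method of Makar-Limanov \cite{MLWeyl} and of Bell and Rogalski \cite{BR1,BR2}, but it yields free group algebras directly. In particular we do not use the older passage from free algebras to free group algebras that was shown to be false in \cite{S2}. The second tool bounds from below the degree of an eigenvalue of a certain operator in two variables.

The main result is proved in Section~\ref{sec:main}, separately for three types of groups. That section ends with a description of the cases left open. Section~\ref{sec:consequences} treats uncountable centers and noetherian domains.

\section{Preliminaries}\label{sec:prelim}

Free monoids, free algebras and free group algebras have rank two. In a domain, two elements that generate a free (group) algebra over the prime field also do so over every central subfield \cite[Lemma~1]{MM}, \cite[Lemma~2.1]{GS}. We therefore often omit the field.

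\subsection{Groups}

A group is \emph{locally indicable} if each nontrivial finitely generated subgroup maps onto $\ZZ$. Orderable groups have this property. Let $\HH=\langle x,y\mid [x,y]\text{ central}\rangle$ be the Heisenberg group. Every noncommutative torsion-free nilpotent group contains a copy of $\HH$. A \emph{section} of a group is a quotient of a subgroup. We use three facts.
\begin{enumerate}[(G1)]
\item If $G$ is finitely generated and has no free monoid, then $[G,G]$ is finitely generated \cite{LMR}. Hence so is every subgroup containing $[G,G]$.
\item A polycyclic group with no free monoid is nilpotent-by-finite \cite{Ros}.
\item A noncommutative orderable group contains a free monoid or has $\HH$ as a section \cite[Section~3]{S1}.
\end{enumerate}

\subsection{Hughes-free skew fields of fractions}

Let $K*G=\bigoplus_{g\in G}K\bar g$ be a crossed product of a locally indicable group over a skew field, and let $D$ be a skew field of fractions of $K*G$. For $A\leq G$, let $D(A)$ be the skew subfield generated by $K*A$. One calls $D$ \emph{Hughes-free} if the powers of $\bar g$ are linearly independent over $D(B)$ whenever $A$ is finitely generated, $B\lhd A$, and $A/B$ is infinite cyclic with generator $gB$.

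Such a $D$ is unique if it exists, and for ordered $G$ it is the Malcev-Neumann skew field of fractions \cite{Hughes}. It exists for all group algebras of locally indicable groups over fields of characteristic zero \cite{JL}.

By \cite[Corollary~8.3]{Gr}, representatives of distinct cosets of any subgroup $B$ are linearly independent over $D(B)$. So for $B\lhd A$ the skew field $D(A)$ contains a crossed product $D(B)*(A/B)$. If $A/B$ is poly-$\ZZ$, this is an Ore domain with skew field of fractions $D(A)$. If $A/B\cong\ZZ$, then $D(A)$ embeds in a skew Laurent series ring over $D(B)$.

\begin{lem}\label{lem:magnus}
Let $\prod_{n\geq0}R_n$ be the completion of a graded algebra. If $u,v\in R_d$, $d>0$, generate a free algebra, then $1+u$ and $1+v$ generate a free group algebra.
\end{lem}

\begin{proof}
Comparing homogeneous components shows that the ring of noncommutative power series in $u,v$ embeds. Now use the Magnus-Fox embedding \cite[Theorem~4.3]{Fox}, which is valid over any field.
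\end{proof}

\subsection{Algebraic elements}

In a skew field $Q$, write $C(a)$ for the centralizer of $a$. An element is \emph{left algebraic} over a skew subfield if its powers are left linearly dependent over it, and similarly on the right. Call nonzero elements $(a,b)$ a \emph{transcendental pair} if $b$ is neither left nor right algebraic over $C(a)$.

The letters $t,t_1,t_2,\dots$ denote central indeterminates. The centralizer in $Q(t)$ of a subset of $Q$ is $C(t)$, where $C$ is its centralizer in $Q$ \cite[Section~2]{BR2}. By comparing coefficients, a transcendental pair in $Q$ remains one in $Q(t)$. The next argument is also found in \cite[Section~4]{BR2}.

\begin{lem}\label{lem:rank}
For nonzero $a,b\in Q$, the following are equivalent.
\begin{enumerate}[\rm(1)]
\item $b$ is left algebraic over $C(a)$.
\item There are $e_0,\dots,e_d\in Q$, not all zero, with $\sum_i e_ia^jb^i=0$ for all large $j$.
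\item $a$ is right algebraic over $C(b)$.
\end{enumerate}
In particular, being a transcendental pair is a symmetric relation.
\end{lem}

\begin{proof}
The tuples in (2), together with zero, form a left $Q$-space stable under conjugation by $a$. A nonzero tuple of minimal support with one entry equal to $1$ is fixed by this conjugation. This gives (1).

If (1) holds, all powers of $b$ lie in a finite-dimensional left $C(a)$-space. So the matrix $(a^jb^i)_{i,j\geq0}$ has finite rank, and this in turn implies (2). The same argument with columns shows that finite rank is equivalent to (3).
\end{proof}

\section{Technical results}\label{sec:technical}

\subsection{Free products of algebras of rational functions}\label{sec:freeproducts}

Let $E_0*\ZZ^2$ be a crossed product over a skew field, let $k\subseteq E_0$ be a central subfield of it, and let $Q$ be its Ore skew field of fractions. Fix nonzero homogeneous elements $a,b$ of degrees $(1,0)$ and $(0,1)$, and put $s=a^{-1}b$. Let $E$ be the skew field generated by $E_0$ and $s$, and let $\hat E=E_0((s))$ be its completion. Then
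\[
R=\bigoplus_{n\in\ZZ}Ea^n=\bigoplus_{n\in\ZZ}Eb^n
\]
is a skew Laurent polynomial ring with skew field of fractions $Q$. We expand $X\in Q$ as a Laurent series $\sum_N X_N$, with $X_N\in Ea^N$.

The $k$-linear operators
\[
\sigma(e)=a^{-1}ea,\qquad \beta(e)=a^{-1}eb=\sigma(e)s
\]
act on $\hat E$ and preserve $E$. The first preserves each $E_0s^n$, and the second raises the $s$-adic order by one. Thus $g(\beta)$ is defined for every $g=\sum g_nT^n\in k[[T]]$. Note that $\beta^n(e)=\sigma^n(e)c_n$, where $c_n=a^{-n}b^n\in E_0s^n$.

Fix a finite set $\Lambda\subseteq k^\times$. Let $I$ be the $k$-span of the functions $(1-\lambda T)^{-m}$ with $\lambda\in\Lambda$ and $m\geq1$. Then $\OO=k\oplus I$ is the algebra of rational functions whose poles on the projective line lie in $\Lambda^{-1}$. Let $L$ be the set of elements of $E$ killed by a power of $\prod_{\lambda,\mu\in\Lambda}(\sigma-\lambda/\mu)$. We say that $(a,b)$ satisfies $(*)$ if, for each $\mu\in\Lambda$, the map
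\[
I\otimes_kL\longrightarrow\hat E/E,\qquad g\otimes e\longmapsto g(\mu^{-1}\beta)(e),
\]
is injective. Exchanging $a$ and $b$ replaces $s$ by $s^{-1}$ and leaves $E$ and $R$ unchanged.

\begin{prop}\label{prop:freeproduct}
If $(a,b)$ and $(b,a)$ satisfy $(*)$, then $\OO(a)$ and $\OO(b)$ generate their free product over $k$. Consequently, $U(a)$ and $U(b)$ generate a free group algebra for every nonconstant unit $U$ of $\OO$.
\end{prop}

\begin{proof}
Fix a $k$-basis of $I$. A \emph{word} of length $n$ is an expression $f_1(x_1)\cdots f_n(x_n)$, where the $f_i$ belong to this basis and the $x_i$ are alternately $a$ and $b$. We show that the words of positive length are left linearly independent over $E$ modulo $R$.

\smallskip
\emph{Step 1.} Let $x\in\{a,b\}$. Clearing denominators and comparing degrees shows that $E\otimes_kI\cong EI(x)$ and $EI(x)\cap R=0$. The space
\[
J_x=(R+EI(x))/R
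\]
is a left $R$-module. Filtering by the order of poles, we see that it is a union of modules of finite length. Their composition factors are the modules $R/R(1-\lambda x)$, $\lambda\in\Lambda$, which are one-dimensional over $E$.

Let $\MM_n$ be the sum of $R$ and the left $E$-span of the words of length at most $n$. It is a left $R$-module. Let $\NN_n=\bigoplus_{(x,w)}J_x$, where $w$ runs over the words of length $n-1$ not beginning with a function of $x$. Right multiplication by the words $w$ gives an $R$-linear surjection
\[
\pi_n\colon \NN_n\longrightarrow \MM_n/\MM_{n-1}.
\]
It suffices to show that every $\pi_n$ is injective.

\smallskip
\emph{Step 2.} Fix $\mu\in\Lambda$. We record three observations.
\begin{enumerate}[(i)]
\item If $(1-\mu a)X\in R$, then the sequence $\mu^{-N}a^{-N}X_N\in E$ is eventually constant.
\item If $X'\in EI(b)$, then $\mu^{-N}a^{-N}X'_N\to0$ in $\hat E$. Indeed, for $X'=eg(b)$ this term is $\mu^{-N}g_N\beta^N(e)$. Together with (i), this shows that $1-\mu a$ acts injectively on $J_b$.
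\item If $Y\in EI(a)$ and $(1-\mu a)Y\in R$, then $Y=(1-\mu a)^{-1}e$ with $e\in L$.
\end{enumerate}
To prove (iii), note that $TI\subseteq k+I$. So $e=(1-\mu a)Y$ lies in $(E+EI(a))\cap R=E$. Now $Y=\sum_m\mu^m\sigma^{-m}(e)a^m$. The coefficient sequence of an element of $EI(a)$ satisfies a linear recurrence with characteristic roots in $\Lambda$. Hence a power of $\prod_\lambda(\mu\sigma^{-1}-\lambda)$ kills $e$, and $e\in L$.

\smallskip
\emph{Step 3.} Suppose that $n$ is least with $\ker\pi_n\neq0$. This kernel has a simple submodule. By symmetry we may assume that it contains a nonzero element killed by $1-\mu a$, for some $\mu\in\Lambda$. By (ii), the components of this element in the copies of $J_b$ vanish. Since $J_a$ embeds in $Q/R$, we have $n\geq2$. By (iii) we obtain a relation
\[
\sum_{g,w}(1-\mu a)^{-1}e_{g,w}\,g(b)\,w+V=0,\qquad V\in \MM_{n-1}.
\]
Here $g$ runs over the basis of $I$, the words $g(b)w$ have length $n-1$, and the $e_{g,w}\in L$ are not all zero. Fix $w$ for which the elements $e_g=e_{g,w}$ are not all zero.

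Multiply the relation on the left by $1-\mu a$, and take its $(b,w)$-component in $\MM_{n-1}/\MM_{n-2}\cong\NN_{n-1}$. If $X'\in EI(b)$ represents that component of $V$, we find that
\[
X=\sum_g(1-\mu a)^{-1}e_g\,g(b)+X'
\]
satisfies $(1-\mu a)X\in R$. Expanding,
\[
\mu^{-N}a^{-N}X_N=\sum_g\sum_{m=0}^N g_m\mu^{-m}\beta^m(e_g)+\mu^{-N}a^{-N}X'_N .
\]
Let $N\to\infty$. By (i) and (ii), $\sum_g g(\mu^{-1}\beta)(e_g)\in E$, contrary to $(*)$.

\smallskip
The last assertion follows because $k[U^{\pm1}]\subseteq\OO$ is a Laurent polynomial ring.
\end{proof}

\begin{coro}\label{coro:criterion}
Suppose that $Q$ has characteristic zero and contains no nonzero elements $u,v$ with $uv-vu=1$ or $uv=2vu$. If $(a,b)$ is a transcendental pair, then $(1-a)(1-2a)^{-1}$ and $(1-b)(1-2b)^{-1}$ generate a free group algebra.
\end{coro}

\begin{proof}
Take $k=\QQ$ and $\Lambda=\{1,2\}$. By symmetry it suffices to check $(*)$ for $(a,b)$.

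By hypothesis $2^{\pm1}$ are not eigenvalues of $\sigma$. If $c=\sigma(e)-e$ were nonzero and fixed by $\sigma$, then $u=a^{-1}c^{-1}e$ would satisfy $ua-au=1$. Thus $L$ is the fixed skew field of $\sigma$ in $E$.

Let $T$ act on $I\cong(k[T]+I)/k[T]$ by multiplication. The kernel of the map in $(*)$ is stable under $T$. If it is nonzero, it contains an element $(1-\lambda T)^{-1}\otimes e$ with $0\neq e\in L$. Since $\beta^n(e)=ec_n$, we get
\[
\sum_{n\geq0}(\lambda/\mu)^nc_n\in E.
\]
Clear a left denominator in $E_0[s]$ and compare components. This gives $q_0,\dots,q_d\in Q$, not all zero, with $\sum_iq_ic_{n+i}=0$ for all large $n$. Cancelling $b^n$ on the right gives $\sum_i(q_ia^{-i})a^{-n}b^i=0$. By Lemma~\ref{lem:rank}, $b$ is left algebraic over $C(a^{-1})=C(a)$, a contradiction.
\end{proof}

\subsection{Eigenvalues in two variables}

Let $\Omega$ be a field of characteristic zero. Let $W$ be an $\Omega$-space with a possibly infinite basis $(w_x)_{x\in X}$, indexed by a subset $X\subseteq\Omega$. Operators act on the right, and we write $w_xu=\sum_yu_{xy}w_y$. Let $\Gamma(u)$ be the graph on $X$ in which $x$ and $y$ are adjacent when $u_{xy}u_{yx}\neq0$.

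\begin{lem}\label{lem:eigenvalue}
Let $a$ be the operator $w_xa=xw_x$, let $v$ be an invertible operator, and put $u=v^{-1}$. Suppose that
\[
\eta=(t_1-a)\,v\,(t_2-a)\,v,
\]
acting on $W\otimes_\Omega\overline{\Omega(t_1,t_2)}$, has an eigenvalue of degree $n$ over $\Omega(t_1,t_2)$. Then $\Gamma(u)$ has a connected component with at most $2n$ vertices.
\end{lem}

\begin{proof}
Let $f=\sum_{i=0}^nf_iT^{n-i}$, with $f_0=1$, be the minimal polynomial of the eigenvalue. All roots of $f$ are eigenvalues. Given a valuation of $\overline{\Omega(t_1,t_2)}$ that is trivial on $\Omega$, an eigenvector can be scaled to be \emph{primitive}: its finitely many nonzero coordinates are integral and one is a unit. Hence an operator with integral entries has integral eigenvalues.

Put $P=u(t_2-a)^{-1}u$, so that $\eta^{-1}=P(t_1-a)^{-1}$. We apply the last remark three times.
\begin{itemize}
\item Applied to $\eta$, it gives $f_i\in\Omega[t_1,t_2]$.
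\item Applied to $\eta^{-1}$, it shows that every prime factor of $f_n$ is $t_1-x$ or $t_2-x$ for some $x\in X$.
\item Applied to $\eta/t_j$ and its inverse at $t_j=\infty$, it shows that $f_n$ has degree $n$ in each $t_j$.
\end{itemize}
So the sets $X_j=\{x\in X: t_j-x\text{ divides }f_n\}$ satisfy $1\leq|X_j|\leq n$.

Fix $x\in X_1$, and extend the $(t_1-x)$-adic valuation to a valuation $\nu$ of the algebraic closure. The number $m$ of roots $\theta$ of $f$ with $\nu(\theta)>0$ is positive. For such a root, let $w=\sum\gamma_yw_y$ be a primitive eigenvector. Then
\[
w(t_1-a)=\theta\,wP,
\]
and $P$ has integral entries. Hence $\nu(\gamma_y)>0$ for $y\neq x$, and $\gamma_x$ is a unit. Comparing $x$-coordinates gives $(t_1-x)/\theta\equiv P_{xx}$ modulo the maximal ideal. For the other roots, $(t_1-x)/\theta\equiv0$. Summing over all roots,
\begin{equation}\label{eq:residue}
-(t_1-x)\frac{f_{n-1}}{f_n}\bigg|_{t_1=x}=mP_{xx}=m\sum_y\frac{u_{xy}u_{yx}}{t_2-y}.
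\end{equation}
By the factorization of $f_n$, the left side has poles only at points of $X_2$. The right side has a pole at each neighbor of $x$. Thus all neighbors of vertices of $X_1$ lie in $X_2$.

Since $\eta$ is conjugate to $(t_2-a)v(t_1-a)v$, the same holds with $X_1$ and $X_2$ exchanged. So $X_1\cup X_2$ is a nonempty union of connected components.
\end{proof}

\section{Main result}\label{sec:main}

\begin{theo}\label{theo:main}
Let $K$ be a skew field, $G$ a locally indicable group, and $K*G$ a crossed product with a Hughes-free skew field of fractions $D$. Then $D$ contains a noncommutative free group algebra over its center in each of the following cases.
\begin{enumerate}[\rm(1)]
\item $G$ contains a free monoid or has $\HH$ as a section. This includes the Malcev-Neumann skew field of fractions of every crossed product of a noncommutative ordered group.
\item $K$ has characteristic zero, $K*G$ is the group ring $K[G]$, and $G$ is not locally abelian-by-finite.
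\end{enumerate}
\end{theo}

The second sentence of (1) follows from the first by (G3). We divide the groups into three types.
\begin{enumerate}[Type 1:]
\item $G$ contains a free monoid.
\item $G$ has no free monoid, but has $\HH$ as a section.
\item $G$ has neither a free monoid nor $\HH$ as a section.
\end{enumerate}

\subsection{Groups of Type 1}

This case follows the argument of \cite{S1,FGS}. Let $x,y$ generate a free monoid, and let $\varphi$ map $A=\langle x,y\rangle$ onto $\ZZ$. We may assume that $\varphi(x)>0$. For large $m$, the elements $g=x^my$ and $h=yx^m$ have the same positive image under $\varphi$, and they generate a free monoid. So $\bar g,\bar h$ generate a free algebra. Apply Lemma~\ref{lem:magnus} in the skew Laurent series ring over $D(\ker\varphi)$. It shows that $1+\bar g$ and $1+\bar h$ generate a free group algebra. \qed

\subsection{Groups of Type 2}

\begin{prop}\label{prop:heisenberg}
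Let $K*\HH$ be any crossed product over a skew field, and let $k\subseteq K$ be a central subfield of $K*\HH$. For every finite $\Lambda\subseteq k^\times$, the algebras $\OO(\bar x)$ and $\OO(\bar y)$ generate their free product in the Ore skew field of fractions of $K*\HH$.
\end{prop}

\begin{proof}
Use Section~\ref{sec:freeproducts} with $a=\bar x$ and $b=\bar y$, and with $E_0$ generated by $K$ and the center of $\HH$. By symmetry it suffices to check $(*)$ for $(a,b)$.

Choose the generator $z$ of the center so that $\sigma(s)\in K^\times\bar z^{-1}s$. Let $\nu$ be the $\bar z$-adic valuation of $E_0$. It is trivial on $K$ and invariant under conjugation by $a$ and $b$. Setting $\nu(es^n)=\nu(e)$ for $e\in E_0$, we have $\nu(ee')=\nu(e)+\nu(e')$ for homogeneous $e,e'\in\hat E$. Moreover,
\[
\nu(\sigma(e))=\nu(e)-n\quad(0\neq e\in E_0s^n),\qquad \nu(c_n)=-n(n-1)/2 .
\]
On a finite-dimensional $k$-subspace of $E_0s^n$, the function $\nu$ takes finitely many values. The $\sigma$-orbit of each homogeneous component of an element of $L$ spans such a subspace. Therefore $L\subseteq E_0$.

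Let $\sum_jg_j\otimes e_j\in I\otimes L$ be nonzero, with the $e_j$ linearly independent. The component in $E_0s^n$ of $\sum_jg_j(\mu^{-1}\beta)(e_j)$ is
\[
\mu^{-n}\sigma^n\Big(\sum_jg_{j,n}e_j\Big)c_n .
\]
It is nonzero for infinitely many $n$, because $I$ contains no nonzero polynomial. For those $n$ its value is $-n(n-1)/2+O(1)$.

On the other hand, the components $e^{(n)}$ of an element of $E$ eventually satisfy a recurrence $e^{(n)}=\sum_{i=1}^dq_ie^{(n-i)}$, with fixed $q_i\in E_0s^i$. So $\nu(e^{(n)})$ is bounded below by a linear function of $n$. This proves $(*)$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{theo:main} for groups of Type 2.}
Let $A/B\cong\HH$ be a section of $G$. Replacing $K*G$ by $D(B)*(A/B)$, we may assume that $G=\HH$. Let $k$ be the prime field. If $k\neq\FF_2$, choose $\lambda\in k\setminus\{0,1\}$ and apply Proposition~\ref{prop:heisenberg} with $\Lambda=\{1,\lambda\}$. The unit $U=(1-T)/(1-\lambda T)$ of $\OO$ gives the required generators $U(\bar x),U(\bar y)$.

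Now let $k=\FF_2$. If $T^2+T+1$ has no root in $K$, then $K\otimes\FF_4$ is a skew field. Apply the proposition to $(K\otimes\FF_4)*\HH$ with $\Lambda=\FF_4^\times$. For $U=(1+T+T^2)/(1+T)^2$, the resulting generators $U(\bar x),U(\bar y)$ lie in $D$.

Suppose finally that $K$ contains a root $\omega$. If $\omega$ is central in $K$, then $\bar x^2$ and $\bar y^2$ commute with it. If not, all roots in $K$ are conjugate by the Skolem-Noether theorem. In both cases, suitable $K^\times$-multiples of $\bar x^2$ and $\bar y^2$ commute with $\omega$. So the centralizer of $\omega$ in $K*\langle x^2,y^2\rangle$ is a crossed product of a copy of $\HH$ in which $\FF_4$ is central. Apply the proposition to it with $\Lambda=\{1,\omega\}$. \qed

\subsection{Groups of Type 3}

We are now in case (2) of the theorem. For a homomorphism $\varphi\colon A\to\ZZ$, let $\QQ[[A]]_\varphi$ be the ring of series $\sum_{n\geq0}u_n$, where $u_n\in\QQ[A]$ is supported on $\varphi^{-1}(n)$.

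Call a group \emph{good} if it has a subgroup $A$, a homomorphism $\varphi\colon A\to\ZZ$, and elements $p_1,p_2,q_1,q_2\in\QQ[A]$ supported where $\varphi>0$, such that
\[
(1+p_1)(1+q_1)^{-1}\quad\text{and}\quad(1+p_2)(1+q_2)^{-1}
\]
generate a free group algebra in $\QQ[[A]]_\varphi$. A group with a good section is good, because the $p_i$ and $q_i$ can be lifted. If $G$ is good, then $D$ contains a free group algebra, because $\QQ[[A]]_\varphi$ and $D(A)$ lie in the same skew Laurent series ring over $D(\ker\varphi)$. It therefore suffices to prove the following.

\begin{prop}\label{prop:good}
Let $G$ be a finitely generated locally indicable group of Type~$3$ that is not abelian-by-finite. Then $G$ is good.
\end{prop}

\begin{proof}
\emph{Step 1: reductions.} Put $N_0=G$, and let $N_{i+1}/[N_i,N_i]$ be the torsion subgroup of $N_i/[N_i,N_i]$. By (G1), each $N_i$ is finitely generated, so $G/N_i$ is poly-$\ZZ$. By (G2), and since $\HH$ is not a section, $G/N_i$ is abelian-by-finite. Thus $N_i\neq1$, and local indicability shows that $N_i/N_{i+1}$ is infinite. So the Hirsch length of $G/N_i$ tends to infinity.

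Replace $G$ by $G/\bigcap N_i$ and then by a subgroup of finite index, and replace the $N_i$ by the induced chain. We retain that $G$ is finitely generated without free monoids, and that the $G/N_i$ are poly-$\ZZ$ and abelian-by-finite, with Hirsch length tending to infinity. We gain that $\bigcap N_i=1$ and that there is a surjection
\[
\psi=(\psi_1,\dots,\psi_6)\colon G\to\ZZ^6.
\]
Let $x_1,\dots,x_6$ lift the standard basis. The kernel $N$ of $\psi$ is finitely generated by (G1).

Let $\Delta_i$ be the Ore skew field of fractions of $\QQ[G/N_i]$. It is finite dimensional over its center. The ring $\QQ[G]$ embeds in a nonprincipal ultraproduct of the $\Delta_i$, so it is a domain.

Suppose that $\QQ[N]$ is not an Ore domain. Choose nonzero $u,v\in\QQ[N]$ with $u\QQ[N]\cap v\QQ[N]=0$. Then $u\QQ[G]\cap v\QQ[G]=0$, and so $ux_1,vx_1$ generate a free algebra. By Lemma~\ref{lem:magnus} with $\varphi=\psi_1$, the group $G$ is good.

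We may thus assume that $\QQ[N]$ is an Ore domain. Then so are $\QQ[G]$ and the group algebras of all subgroups of $G$. The skew field of fractions $Q$ of $\QQ[G]$ embeds in the ultraproduct. Taking reduced traces and norms in the $\Delta_i$, we see that $Q$ has no nonzero elements with $uv-vu=1$ or $uv=2vu$. This allows us to use Corollary~\ref{coro:criterion} inside $Q$.

Let $H_j$ be the subgroup of elements of $G$ that commute with some positive power of $x_j$.

\smallskip
\emph{Step 2: some $H_j$ has infinite index.} Say this holds for $H=H_1$. Let $S\ni1$ be a finite generating set of $N'=\ker(\psi_1,\psi_2)$, and put
\[
a=x_1,\qquad b=\sum_{g\in S}gx_2 .
\]
These elements have degrees $(1,0)$ and $(0,1)$ for the grading by $G/N'\cong\ZZ^2$. We claim that $(a,b)$ is a transcendental pair. Corollary~\ref{coro:criterion} then shows that $G$ is good, with $\varphi=\psi_1+\psi_2$.

Suppose that $b$ is left algebraic of degree $n$ over $C(a)$. For each $m$, write $b^m=\sum_{i<n}e_ib^i$ with $e_i\in C(a)$. Choose a nonzero $d\in\QQ[G]$ with all $de_i\in\QQ[G]$. For every $j$,
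\begin{equation}\label{eq:cosets}
d\,a^jb^ma^{-j}=\sum_{i<n}(de_i)\,a^jb^ia^{-j}.
\end{equation}
If $Hg\neq Hg'$, the elements $a^jgg'^{-1}a^{-j}$, $j\in\ZZ$, are pairwise distinct. So for fixed $f,f'\in G$ and large $j$ we have $fa^jga^{-j}\neq f'a^jg'a^{-j}$. Hence, for large $j$, equation \eqref{eq:cosets} still holds when $b^m$ and the $b^i$ are replaced by their parts supported on any one right coset of $H$. Since $\QQ[G]$ is a domain, $b^m$ is supported on the finitely many cosets that meet the supports of $1,b,\dots,b^{n-1}$.

The coefficients of $b$ are positive, so the support of $b^m$ is $(Sx_2)^m$. Thus the orbit of $H$ in $H\backslash G$ under the monoid generated by $Sx_2$ is finite. It is then invariant under the group $\langle Sx_2\rangle=\langle N',x_2\rangle$. But $G=\langle x_1\rangle\langle N',x_2\rangle$ and $x_1\in H$. So $H$ has finite index, a contradiction.

If $b$ is right algebraic over $C(a)$, apply the involution $g\mapsto g^{-1}$. The image of $b$ has positive coefficients, and its support generates the same group. The same argument gives a contradiction, and the claim follows.

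\smallskip
\emph{Step 3: every $H_j$ has finite index.} Then $H_j$ is finitely generated, so a power of $x_j$ centralizes it. Hence suitable positive powers $t_j$ of the $x_j$ are central elements of $\bigcap_jH_j$. The group $M=N\cap\bigcap_jH_j$ is finitely generated, and
\[
A=M\times\langle t_1\rangle\times\dots\times\langle t_6\rangle\leq G .
\]
We may treat the $t_j$ as central indeterminates over $\QQ[M]$.

Let $\{g_1,\dots,g_l\}$ be a generating set of $M$ closed under inversion, and put
\[
a=\sum_{j=1}^lg_j,\qquad v=1+t_3\sum_{j=1}^lt_4^jg_j,\qquad \eta=(t_1-a)v(t_2-a)v .
\]
Let $Q'\subseteq Q$ be the skew field generated by $\QQ[M]$ and $t_1,\dots,t_4$. We claim that $(a,\eta)$ is a transcendental pair in $Q'$. Granting this, Corollary~\ref{coro:criterion} applies to $at_5$ and $\eta t_6$ in $Q'[t_5^{\pm1},t_6^{\pm1}]$. It shows that $G$ is good, with $\varphi$ the total degree in $t_5,t_6$.

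The groups $B_i=MN_i/N_i$ are torsion-free and abelian-by-finite, and their Hirsch lengths tend to infinity. Let $A_i$ be the translation subgroup of $B_i$. It is free abelian, normal and self-centralizing, of finite index $h_i$. Since $M$ has only finitely many subgroups of each index, and these are finitely generated, $h_i\to\infty$.

Let $\Delta'_i$ be the skew field of fractions of $\QQ[B_i]$. It has degree $h_i$ over its center, and the field of fractions $F_i$ of $\QQ[A_i]$ is a maximal subfield. The skew field $Q'$ embeds in an ultraproduct of the $\Delta'_i(t_1,\dots,t_4)$.

Suppose that $\eta$ satisfies a monic left or right equation of degree $n$ over $C(a)$. Then the same is true in $\Delta'_i(t_1,\dots,t_4)$ for infinitely many $i$. Fix such an $i$. Embed $F_i$ in $\CC$ by sending a basis of $A_i$ to algebraically independent numbers of modulus one. Then
\[
W=\CC\otimes_{F_i}\Delta'_i
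\]
is an irreducible unitary representation of $B_i$ of dimension $h_i$, on which $a$ is Hermitian.

We show that $a$ has distinct eigenvalues on $W$. Its characteristic polynomial is the reduced characteristic polynomial of $a\in\Delta'_i$. It is therefore a power of a monic polynomial that is irreducible over the center. Both polynomials have coefficients in the integrally closed ring $\QQ[A_i]$. Under the augmentation of $\QQ[A_i]$, the first becomes the characteristic polynomial of $a$ on $\QQ[B_i/A_i]$. This has $l$ as a simple root, because it belongs to the adjacency matrix of a connected $l$-regular multigraph. So the exponent of the power is one, as required.

Take an orthonormal eigenbasis $(w_x)_{x\in X}$ for $a$, and work over $\Omega=\CC(t_3,t_4)$. We have $(g_j^{-1})_{yx}=\overline{(g_j)_{xy}}$, and
\[
u=v^{-1}\equiv1-t_3\sum_jt_4^jg_j\pmod{t_3^2}.
\]
Hence distinct $x,y$ are adjacent in $\Gamma(u)$ whenever some $(g_j)_{xy}\neq0$. Since $W$ is irreducible, $\Gamma(u)$ is connected.

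The coefficients of the equation for $\eta$ commute with $a$, so they act diagonally. Apply the equation to $w_x$ if it is a left equation, and to the dual basis vector if it is a right equation. In both cases $\eta$ has an eigenvalue of degree at most $n$ over $\Omega(t_1,t_2)$. Lemma~\ref{lem:eigenvalue} gives $h_i\leq2n$. This is false for large $i$, which proves the claim.
\end{proof}

This completes the proof of Theorem~\ref{theo:main}.

\subsection{Remarks}

If $K$ is commutative and $G$ is locally abelian-by-finite, every finitely generated subalgebra of the Hughes-free skew field of $K[G]$ satisfies a polynomial identity. So over a field of characteristic zero, the condition in Theorem~\ref{theo:main}(2) is necessary as well as sufficient.

The generators for Type~2 are uniform. Suppose that $\langle x,y\rangle$ maps onto $\HH$, sending $x,y$ to its generators, and that the characteristic is not two. Then $(1-\bar x)(1+\bar x)^{-1}$ and $(1-\bar y)(1+\bar y)^{-1}$ generate a free group algebra, whatever the action and the twisting.

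Proposition~\ref{prop:good} is not vacuous. It applies to Grigorchuk's torsion-free group of intermediate growth, which is abelian-by-torsion and locally indicable; see \cite{GM,LMR}.

For groups of Type~3 we do not obtain the result in positive characteristic or for general crossed products. The proof uses positivity of coefficients twice: to compute the support of $b^m$, and to find a simple eigenvalue of $a$. The first use is borrowed from Herstein's proof that a group algebra of characteristic zero is algebraic only when the group is locally finite; see \cite{Pass}.

\section{Some consequences of the method}\label{sec:consequences}

\begin{theo}\label{theo:uncountable}
Let $D$ be a skew field of characteristic zero with uncountable center $Z$. Suppose that $D$ has a maximal subfield $F$ that is finitely generated over $Z$. Then either $D$ contains a noncommutative free group algebra over $Z$, or the skew subfield generated by $Z$ and any finite subset of $D$ is finite dimensional over its center. In particular, $D$ satisfies {\rm(GA)}.
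\end{theo}

We use the following published results, in which $D$ has characteristic zero and uncountable center.
\begin{enumerate}[(U1)]
\item If $D(t)$ contains a free algebra, so does $D$ \cite[Proposition~2.1]{BR2}. If $D$ contains a free algebra, it contains a free group algebra \cite{GS}.
\item If $D$ contains $u,v$ with $uv-vu=1$, it contains a free algebra \cite{MLWeyl}.
\item If $D$ contains no free algebra and $0\neq a\in D$, then either all elements of $D$ are left algebraic over $C(a)$, or all are right algebraic over $C(a)$ \cite[Theorem~1.1]{BR2}.
\end{enumerate}

\begin{proof}
Suppose that $D$ contains no free group algebra. By (U1), no $D(t_1,\dots,t_m)$ contains a free algebra. Write $[a,d]=ad-da$. In all these skew fields,
\begin{equation}\label{eq:semisimple}
[a,[a,d]]=0\quad\text{implies}\quad[a,d]=0 .
\end{equation}
Otherwise $c=[a,d]$ would satisfy $[a,dc^{-1}]=1$, contrary to (U2).

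\smallskip
\emph{Step 1: reduction to $F=C(a)$.} The field $F$ is the centralizer of a finite subset $\{a_1,\dots,a_r\}$ of $F$. Suppose that $r\geq2$ and that $\sum d_nt^n\in D((t))$ commutes with $a_1+ta_2$. Then
\[
[a_1,d_n]=-[a_2,d_{n-1}].
\]
If $d_{n-1}$ commutes with $a_1$, so does the right side, and both sides vanish by \eqref{eq:semisimple}. By induction, all $d_n$ commute with $a_1$ and $a_2$. So $F(t)$ is the centralizer in $D(t)$ of the $r-1$ elements $a_1+ta_2,a_3,\dots,a_r$.

It suffices to prove the second alternative for $D(t)$. Repeating this step, we may assume that $F=C(a)$ for a single nonzero $a\in F$.

Apply (U3) to $D(t_1,t_2)$, passing to the opposite ring if necessary. Every element of $D(t_1,t_2)$ is then left algebraic over $F(t_1,t_2)$. In particular, every element of $D$ is left algebraic over $F$.

\smallskip
\emph{Step 2: $a$ is diagonalizable with simple eigenvalues.} Let $\Omega$ be an algebraic closure of $F$. For a $Z$-embedding $\chi\colon F\to\Omega$, put $W_\chi=\Omega\otimes_{\chi,F}D$. Write $W$ for the space given by the inclusion.

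The $(F,D)$-bimodule $D$ is simple, and its endomorphism ring is the centralizer of $F$, which is $F$. By the density theorem, each $W_\chi$ is a simple $(\Omega,D)$-bimodule. For $b,d\in D$ with $d\neq0$, the element $dbd^{-1}$ is left algebraic over $F$, so $\sum_iFdb^i$ is finite dimensional. Thus every element of $D$ acts locally finitely on $W$.

Let $X\subseteq\Omega$ be the set of eigenvalues of $a$ on $W$, and let $x\in X$. Finitely many generators of $F$ act on the $x$-eigenspace as commuting locally finite operators. So they have a common eigenvector $w_x$ in it. Then $w_xf=\chi(f)w_x$ for all $f\in F$, where $\chi$ is a $Z$-embedding with $\chi(a)=x$. By simplicity,
\begin{equation}\label{eq:iso}
W_\chi\longrightarrow W,\qquad \omega\otimes d\longmapsto\omega\,w_xd,
\end{equation}
is an isomorphism.

By \eqref{eq:semisimple}, the generalized kernel of the $F$-linear operator $d\mapsto da-ad$ on $D$ is the line $F$. Extend scalars along $\chi$ and use \eqref{eq:iso}. We find that the generalized $x$-eigenspace of $a$ on $W$ is the line $\Omega w_x$. Hence $(w_x)_{x\in X}$ is a basis of $W$. For the eigenvalue $x_0=a\in\Omega$, we take $w_{x_0}=1\otimes1$.

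\smallskip
\emph{Step 3: homogeneity.} Given $x$ and $\chi$ as above, extend $\chi$ to an embedding $\Omega\to\Omega$, still denoted $\chi$. By \eqref{eq:iso}, the map
\[
W\longrightarrow W,\qquad\omega\otimes d\longmapsto\chi(\omega)w_xd,
\]
is injective and $\chi$-semilinear, and it commutes with $D$. It sends each $w_y$ to a nonzero multiple of $w_{\chi(y)}$, and $\chi(x_0)=x$. Therefore, for every $d\in D$ and $y\in X$,
\begin{equation}\label{eq:homogeneity}
\{y'\in X:d_{\chi(y)y'}\neq0\}=\chi\big(\{y'\in X:d_{yy'}\neq0\}\big).
\end{equation}

\smallskip
\emph{Step 4: a finite-dimensional invariant subspace.} Let $S\ni1$ be a finite subset of $D$. Let $Y$ be the finite set of $y\in X$ with $g_{x_0y}\neq0$ for some $g\in S$. For $y\in Y$, the $Z$-linear maps $d\mapsto d_{x_0y}$ and $d\mapsto d_{yx_0}$ are nonzero, because $W$ is simple. As $Z$ is infinite, some $u\in D$ lies outside all their kernels. By \eqref{eq:homogeneity}, for all $x,y\in X$,
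\begin{equation}\label{eq:edges}
g_{xy}\neq0\text{ for some }g\in S\quad\text{implies}\quad u_{xy}u_{yx}\neq0 .
\end{equation}

Put $v=u^{-1}$ and $\eta=(t_1-a)v(t_2-a)v$. By Step~1, $\eta$ is left algebraic over $F(t_1,t_2)$. So a nonzero polynomial in $\eta$ over $\Omega(t_1,t_2)$ kills $w_{x_0}$, and $\eta$ has an eigenvalue over the algebraic closure of that field. By Lemma~\ref{lem:eigenvalue}, $\Gamma(u)$ has a finite connected component.

By \eqref{eq:edges}, the corresponding vectors $w_x$ span a nonzero finite-dimensional subspace that is stable under $S$. Nonzero elements of $D$ act injectively, so the elements preserving this subspace form a skew subfield. This skew subfield contains $Z$ and $S$, and it embeds in a matrix ring over $\Omega$. By Kaplansky's theorem, each of its skew subfields is finite dimensional over its center.
\end{proof}

\begin{coro}\label{coro:noetherian}
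Let $k$ be an uncountable algebraically closed field of characteristic zero, and let $A$ be a finitely generated noetherian $k$-algebra that is a domain. Then either $A$ satisfies a polynomial identity, or its skew field of fractions contains a noncommutative free group algebra over its center.
\end{coro}

\begin{proof}
Let $D$ be the skew field of fractions and $F$ a maximal subfield. As in \cite{BR2}, $F$ is finitely generated over $k$, for the following reason. A countably generated noetherian algebra over an uncountable algebraically closed field remains noetherian under every extension of the base field \cite{Bell}. So $A\otimes_kF$ and its localization $D\otimes_kF$ are noetherian. The latter is a free module over $F\otimes_kF$, which is therefore noetherian. By \cite{Vamos}, this forces $F$ to be finitely generated over $k$. Now apply Theorem~\ref{theo:uncountable} to a finite generating set of $A$.
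\end{proof}

We have not been able to remove the hypothesis on maximal subfields from Theorem~\ref{theo:uncountable}. Doing so would in particular solve the Kurosh problem for skew fields of characteristic zero with uncountable center, which the countable example of \cite{OAI} does not decide.

\end{document}
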